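\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}

\title[Von Neumann Algebras of Torelli Groups]{Von Neumann Algebras of Torelli Groups
and Other Normal Subgroups of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Torelli groups, Johnson filtration, $W^*$-superrigidity}
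\subjclass[2020]{Primary 57K20, 46L36; Secondary 20F65, 37A20}

\begin{document}

\begin{abstract}
We prove that the Torelli group of a closed orientable surface of genus $g\geq4$ is
$W^*$-superrigid. Its von Neumann algebra determines it among all countable groups, and every outer
automorphism of this algebra comes from a character and a homeomorphism of the surface. We prove
the same for every normal subgroup of the mapping class group containing a nonperipheral element
supported on a side of genus at most $(g-3)/2$ of a bounding pair. This bound cannot be raised to
$(g-1)/2$. The result applies to every term of the Johnson filtration when $g\geq5$. All of these
groups are also superrigid for reduced $C^*$-algebras and for measure equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface, connected and of genus $g$. We write $\M^*$ for its extended
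mapping class group, $\M$ for the orientation preserving subgroup, and $\T$ for the Torelli group,
the kernel of the action of $\M$ on $H_1(S;\Z)$. The von Neumann algebra $\LL(G)$ of a countable
group $G$ is generated by the left translations $u_x$, $x\in G$, on $\ell^2(G)$. We call $G$
\emph{$W^*$-superrigid} if every isomorphism $\LL(G)\to\LL(\Lambda)$, where $\Lambda$ is an
arbitrary countable group, has the form
\[ u_x\longmapsto \chi(x)\,w\,u_{\delta(x)}\,w^* \]
for a group isomorphism $\delta:G\to\Lambda$, a character $\chi$ of $G$, and a unitary
$w\in\LL(\Lambda)$.

We shall show that $\T$ is $W^*$-superrigid for $g\geq4$, as is a large class of normal subgroups of
$\M$. Some restriction on the genus is necessary. For $g=2$ the group $\T$ is free of infinite rank
\cite{Me}. Since $\LL(\Z)\cong\LL(\Z^2)$, it then has the same algebra as $\T*\Z^2$.

McCarthy and Vautaw \cite{MV} proved that every automorphism of $\T$ is induced by a homeomorphism
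when $g\geq3$. Farb had announced this for $g\geq4$, and Farb and Ivanov \cite{FIv} treated subgroups
of finite index. Brendle and Margalit \cite{BM} extended the result to every normal subgroup $N$ with
$g\geq3\hat g(N)+1$. Here $\hat g(N)$ is essentially the least genus of a one-holed subsurface
supporting a nonperipheral element of $N$. In another direction, Kida \cite{K2} proved that $\M$ is
superrigid for measure equivalence, and Chifan and Kida \cite{CK} did the same for $\T$ and the
Johnson kernel. These theorems say that the group, or the orbits of its actions, remember the
surface. We ask whether $\LL(G)$, in which neither the elements nor the subgroups of $G$ are
distinguished, still remembers it.

The proof has three steps. In the first, we turn an isomorphism $\LL(G)\cong\LL(\Lambda)$ into a
noncommutative coupling of $G$ with itself, and attach a ``random subsurface'' to each subgroup of
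$G$. In the second, we recover nonseparating curves from subsurfaces of about half the size of $S$.
As in \cite{MV}, the image of a curve is read off from bounding pairs containing it, and the work
lies in showing that the choices do not matter. This gives a permutation matrix whose entries are
projections which need not commute. In the third step, we use one-holed tori to show that they do
commute. The result is the following.

\begin{mainthm}\label{main}
Let $N$ be a normal subgroup of $\M$, and let $X$ be a subsurface of genus $k\geq1$ whose boundary
is a bounding pair. Suppose that some element of $N$ is supported in $X$ and moves a curve in $X$.
Suppose that either $g\geq2k+3$, or $g=4$, $k=1$ and $N$ is $\T$ or the Johnson kernel. Let $G$ be a
subgroup of $\M^*$ such that $G\cap N$ has finite index in both $G$ and $N$. Then:
\begin{enumerate}
\item $G$ is $W^*$-superrigid.
\item $\Out(\LL(G))=\Hom(G,S^1)\rtimes(G^*/G)$, where $G^*$ is the normalizer of $G$ in $\M^*$.
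\item If $C^*_r(\Lambda)\cong C^*_r(G)$ for a countable group $\Lambda$, then $\Lambda\cong G$.
\item A countable group which is measure equivalent to $G$ has a homomorphism to $\M^*$ with finite
kernel and with image commensurable with $G$.
\end{enumerate}
\end{mainthm}

In particular, for $g\geq4$,
\[ \Out(\LL(\T))\cong\Hom(\T,S^1)\rtimes\bigl(\mathrm{Sp}(2g,\Z)\rtimes\Z/2\bigr). \]
For $g\geq5$ the theorem applies, with $k=1$, to every term of the Johnson filtration and of the
lower central and derived series of $\T$. It also applies whenever $g\geq2\hat g(N)+3$. The group $N$
need not be finitely generated. Nor need it contain any nontrivial multitwist, and the Johnson terms
beyond the Johnson kernel contain none \cite{BBM}. The theorem is false for $g=2k+1$ (Remark
\ref{rem:sharp}). We do not settle the case $g=2k+2$ for general $N$, or the case of $\T$ in genus $3$.

The first $W^*$-superrigid groups were generalized wreath products, found by Ioana, Popa and Vaes
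\cite{IPV}. We use their comultiplication method and their criterion for unitary conjugacy. Examples
with property (T) are given in \cite{CIOS}, although property (T) alone is not sufficient \cite{Z}.
For surface braid groups, and for mapping class groups and some Torelli groups in genus at most $2$,
there are results on primeness and on $W^*$-superrigidity of group actions \cite{CIK,CK,CKP}. They
rest on normal series which are not available in our setting.

\section{Preliminaries}

A \emph{curve} is an isotopy class of essential simple closed curves, and $D_c$ is the Dehn twist
about $c$. A \emph{multicurve} is a possibly empty set of disjoint curves. Its \emph{pieces} are the
components of $S$ cut along it. Curves in a piece $W$ are understood to be nonperipheral, and
$\Mod(W)$ is the mapping class group of the interior of $W$. Let $\M[3]$ be the kernel of the action
of $\M$ on $H_1(S;\Z/3)$. We need the following results of Ivanov \cite[Chapters 1, 3 and 7]{Iv1}.

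\begin{prop}\label{prop:iv}
Let $L$ be a subgroup of $\M[3]$.
\begin{enumerate}
\item[(a)] Every curve with finite $L$-orbit is fixed by $L$. If $L$ preserves a multicurve, then it
preserves each piece $W$, and its image in $\Mod(W)$ is torsion free.
\item[(b)] There is a canonical multicurve $\sigma(L)$, fixed by $L$, on each of whose pieces $L$
either acts trivially or contains a pseudo-Anosov element. The curves fixed by $L$ are those of
$\sigma(L)$ and those in pieces of the first kind.
\end{enumerate}
Moreover, if a subgroup of $\Mod(W)$ contains two independent pseudo-Anosov elements, then so does
each of its infinite normal subgroups.
\end{prop}

We call the pieces of the second kind the \emph{supporting pieces} of $L$.

From now on $N$, $k$ and $G$ are as in Theorem \ref{main}. Fix a normal subgroup $\Gamma$ of finite
index in $G$ which is contained in $N\cap\M[3]$. For a set $A$ of curves, let $\Gamma_A$ be the
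subgroup of $\Gamma$ fixing every curve of $A$. We call such subgroups \emph{parabolic}. Proposition
\ref{prop:iv} has the following consequences.
\begin{itemize}
\item $\Gamma_A=\Gamma_{A_0}$ for any finite $A_0\subset A$ filling the same subsurface as $A$. So
there are only countably many parabolic subgroups.
\item A parabolic subgroup containing a finite index subgroup of $H\leq\Gamma$ contains $H$.
\item The normalizer in $\Gamma$ of a parabolic subgroup $L$ is $\Gamma_{\sigma(L)}$.
\item If $W$ is a piece of $\sigma$, then the kernel of $\Gamma_\sigma\to\Mod(W)$ is parabolic.
\end{itemize}

Let $\Gamma(W)$ be the group of elements of $\Gamma$ supported in $W$. A piece $W$ is \emph{active} if
some element of $N$ preserves $W$ and moves a curve in $W$. This property is invariant under $\M$,
and the supporting pieces of subgroups of $\Gamma$ are active.

\begin{prop}\label{prop:active}
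If $W$ is active, then $\Gamma(W)$ contains two independent pseudo-Anosov elements of $W$. In
particular, $\Gamma(W)$ is nonamenable, and every piece containing $W$ is active.
\end{prop}

\begin{proof}
Suppose that $f\in N$ preserves $W$ and moves a curve $c$ in $W$. The commutator $D_{f(c)}D_c^{-1}$
lies in $N$, is supported in $W$, and has infinite order in $\Mod(W)$. So the elements of $N$ supported
in $W$ give an infinite normal subgroup of the pure mapping class group of $W$. Apply Proposition
\ref{prop:iv} and pass to powers.
\end{proof}

The subsurface $X$ of Theorem \ref{main} is active, and its complement has genus at least $2$. Hence
the complement of a nonseparating curve, of a nonseparating pair of curves, or of a one-holed torus is
active. An element of $\M^*$ centralizing a finite index subgroup of $\Gamma$ therefore fixes every
nonseparating curve, and is trivial. Thus
\begin{equation}\label{eq:icc}
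\text{every nontrivial element of $\M^*$ has infinitely many $G$-conjugates.}
\end{equation}
In particular, $\LL(G)$ is a factor.

\begin{rem}\label{rem:sharp}
For $k=1$, the subsurface $X$ contains a separating curve of $S$, so it is active for $\T$. By
Proposition \ref{prop:active}, $\T$ contains a nonabelian free group which is supported in $X$ and acts
faithfully on $X$. This group meets every term of the derived series of $\T$ nontrivially, which
justifies the examples in the introduction.

Now suppose that $g=2k+1$. Apply \cite[Theorem 1.1]{CMM} to the union of $X$ and its complement. It
shows that the normal closure of a suitable power of a pseudo-Anosov element of $X$ is a free product
of copies of $F_\infty\times F_\infty$. Replacing one $F_\infty$ by $F_\infty*\Z^2$ changes this group,
since it introduces a copy of $\Z^3$. It does not change the von Neumann algebra.
\end{rem}

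\section{Couplings}

In this section, we replace an isomorphism $\LL(G)\cong\LL(\Lambda)$ by an object on which two copies
of $G$ act in a symmetric way.

A \emph{fundamental projection} for an action on a von Neumann algebra is a projection whose translates
are orthogonal and have sum $1$. Following Ishan, Peterson and Ruth \cite{IPR}, a \emph{coupling} is a
von Neumann algebra $\A\neq0$ with separable predual, a faithful normal semifinite trace $\Tr$, and two
commuting trace preserving actions $\alpha,\beta$ of $G$, each having a fundamental projection of finite
trace. For $H,L\leq G$, let $\A^{H,L}$ be the algebra of elements fixed by $\alpha(H)$ and $\beta(L)$.
Exchanging $\alpha$ and $\beta$ gives the \emph{mirror} coupling. We call a coupling \emph{admissible} if
both it and its mirror satisfy the following condition.
\begin{quote}
If $H\leq G$ and there is a nonzero positive map $\ell^\infty(G)\to\A^{H,1}$ which is equivariant for
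left translation and $\beta$, then $H$ is amenable.
\end{quote}

To verify admissibility, we use the fact that $G$ is exact \cite{H,K1}. Standard facts about exactness
and completely positive maps may be found in \cite{BO}. The use of the bidual in the next proof follows
Boutonnet and Carderi \cite{BC}.

\begin{lem}\label{lem:exchange}
Let $M$ be a $\mathrm{II}_1$ factor which is a unital subalgebra of a von Neumann algebra $\D$. Let $A$
and $B$ be groups of unitaries in $M$, each an orthonormal basis of $L^2(M)$, with $A$ exact. Suppose
that there is a nonzero positive map $\Theta:\ell^\infty(A)\to\D$ which is equivariant for translation
and conjugation by $A$. Then there is such a map for $B$.
\end{lem}

\begin{proof}
Since $A$ is exact, the full and reduced crossed products $\mathcal B=\ell^\infty(A)\rtimes A$ agree and
are nuclear. By the covariant Stinespring theorem, $fa\mapsto\Theta(f)a$ extends to a completely positive
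$C^*_r(A)$-bimodule map $\mathcal B\to\D$. Let $\Theta^{**}:\mathcal B^{**}\to\D$ be its normal extension.

Let $j:M\to C^*_r(A)^{**}\subset\mathcal B^{**}$ be the normal $*$-homomorphism which splits the
canonical surjection onto $M$. The algebra $j(1)\mathcal B^{**}j(1)$ is injective, so $j$ extends to a
unital completely positive map from $\mathbb B(L^2(M))$ into it. The composition of this map with
$\Theta^{**}$ is a positive $M$-bimodule map $\mathbb B(L^2(M))\to\D$ sending $1$ to $\Theta(1)$. Restrict
it to $\ell^\infty(B)$.
\end{proof}

Suppose that $M=\LL(G)=\LL(\Lambda)$, acting on $L^2(M)=\ell^2(\Lambda)$. Write $u_x$ and $\lambda_s$ for
the unitaries coming from $G$ and $\Lambda$, and $\rho$ for the right regular representation of $\Lambda$.
Let
\[ \A=\mathbb B(\ell^2(\Lambda))\mathbin{\overline\otimes}\rho(\Lambda)'', \]
with the tensor product of the usual traces. The involution $(s,t)\mapsto(s^{-1},ts^{-1})$ of
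$\Lambda\times\Lambda$ defines a unitary $U\in\A$. Define embeddings of $M$ in $\A$ by $\pi_1(m)=m\otimes1$
and $\pi_2(m)=U\pi_1(m)U$. Then $\pi_2(\lambda_s)=\rho_s\otimes\rho_s$, so the two images commute. Let
$\alpha_x$ and $\beta_x$ be conjugation by $\pi_1(u_x)$ and $\pi_2(u_x)$. Let $e_0$ be the projection onto
$\delta_1\otimes\ell^2(\Lambda)$.

\begin{prop}\label{prop:wstar}
This is an admissible coupling, and $e_0$ is a fundamental projection for both actions. If
$u_x=\sum_s\hat u_x(s)\lambda_s$, then
\begin{equation}\label{eq:height}
\Tr\bigl(\alpha_x\beta_y(e_0)\,e_0\bigr)\leq\max_s|\hat u_x(s)|^2\qquad(x,y\in G).
\end{equation}
\end{prop}

\begin{proof}
The vectors $u_x\delta_1$ form an orthonormal basis, so $e_0$ is fundamental for $\alpha$. Conjugation by
$U$ fixes $e_0$ and exchanges $\alpha$ and $\beta$. So $e_0$ is fundamental for $\beta$, and the coupling is
isomorphic to its mirror. The operator $e_0\pi_1(\lambda_s)\pi_2(\lambda_t)e_0$ equals $e_0(1\otimes\rho_s)$
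if $s=t$, and is zero otherwise. Hence the left side of \eqref{eq:height} is
$\sum_s|\hat u_x(s)|^2|\hat u_y(s)|^2$, which proves the inequality.

Suppose that we have a nonzero positive $\beta$-equivariant map $\ell^\infty(G)\to\A^{H,1}$. Lemma
\ref{lem:exchange}, applied to $\pi_2(M)\subset\A^{H,1}$, gives a nonzero positive map
$\ell^\infty(\Lambda)\to\A^{H,1}$ which is equivariant for conjugation by $\rho_s\otimes\rho_s$. Apply the
trace to the second tensor factor. We get a nonzero positive map $\ell^\infty(\Lambda)\to\D$, equivariant
for conjugation by $\rho_s$, where $\D$ is the commutant of $\{u_h:h\in H\}$ in $\mathbb B(L^2(M))$.

The group $\Lambda$ is exact, because a group is exact if and only if its von Neumann algebra is weakly
exact \cite{O2}. Apply Lemma \ref{lem:exchange} again, now to $\rho(\Lambda)''=JMJ\subset\D$, where $J$ is
the canonical conjugation. We obtain a nonzero positive map $\Theta:\ell^\infty(G)\to\D$ which is
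equivariant for conjugation by $Ju_xJ$. Since $Ju_hJ\delta_1=u_h^*\delta_1$, the positive functional
$f\mapsto\langle\Theta(f)\delta_1,\delta_1\rangle$ on $\ell^\infty(G)$ is $H$-invariant. It is nonzero,
because $\Theta(1)$ is a nonzero positive element of $(JMJ)'=M$. So $H$ is amenable.
\end{proof}

\begin{prop}\label{prop:abelian}
Every coupling with $\A=L^\infty(\Omega)$ commutative is admissible.
\end{prop}

\begin{proof}
Let $\Theta:\ell^\infty(G)\to\A^{H,1}$ be nonzero, positive and equivariant. Pass to the support $\Omega_0$
of $\Theta(1)$ and divide by $\Theta(1)$, so that $\Theta$ is unital. By exactness there are maps
$\mu_n:G\to\Prob(F_n)$, with $F_n\subset G$ finite, such that $\sup_x\|\mu_n(sx)-s\mu_n(x)\|_1\to0$ for each
$s$. Apply $\Theta$ to each coordinate. This gives $H$-invariant maps $a_n:\Omega_0\to\Prob(G)$ with the same
approximate equivariance.

Let $\Delta\subset\Omega_0$ be a fundamental domain for $\beta$. Put $t_n(s\omega)=a_n(\omega)(s^{-1})$ for
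$\omega\in\Delta$. The integral of $t_n$ is the measure of $\Delta$, and dominated convergence on $\Delta$
gives $\|\alpha_ht_n-t_n\|_1\to0$ for $h\in H$. So $\Omega_0$ has an $H$-invariant mean. Since $H$ has a
fundamental domain, it is amenable.
\end{proof}

\section{Supports}

Until the end of Theorem \ref{thm:coupling}, we fix an admissible coupling $\A$. Objects belonging to its
mirror carry the superscript $\circ$, and everything we prove also holds for the mirror. In this section, we
attach to each subgroup of $\Gamma$ a random parabolic subgroup. The construction combines Popa's
intertwining technique \cite{Po} with the idea of Kida's canonical reduction systems for groupoids \cite{K1}.

A \emph{random element} of a countable set is a family of orthogonal projections in $\A$, indexed by that
set, with sum $1$. Commuting random elements lie in an abelian von Neumann algebra, and we treat them as
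measurable functions. We use the words \emph{almost surely} (a.s.) only for commuting random elements.

Fix a fundamental projection $e_0$ for $\beta$. Put $E(A)=\sum_{x\in A}\beta_x(e_0)$ for $A\subset G$, and
extend $E$ to an equivariant embedding $\ell^\infty(G)\to\A$. Let $L\leq G$. If $d,d'$ are fundamental
projections for $\beta(L)$ and $a\in\A^{1,L}$, then
\[ \Tr(da^*ad)=\sum_{l\in L}\|\beta_l(d')ad\|_2^2=\sum_{l\in L}\|d'a\beta_l(d)\|_2^2=\Tr(d'aa^*d'). \]
Hence $\Tr_L(a)=\Tr(dad)$ is a faithful normal trace on $\A^{1,L}$ which does not depend on $d$. It is
therefore $\alpha$-invariant. It is semifinite, since $\Tr_L(E(Lx))=\Tr(e_0)$. The trace $\tau=\Tr_G$ is
finite, and
\begin{equation}\label{eq:sum}
\Tr_L(a)=\tau\Bigl(\sum_{y\in G/L}\beta_y(a)\Bigr)\qquad(0\leq a\in\A^{1,L}).
\end{equation}

Call a projection $p\in\A^{H,L}$ \emph{$(H,L)$-finite} if $\Tr_L(p)<\infty$. Let $e(H,L)$ be the supremum of
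these projections. It is central in $\A^{H,L}$, it decreases as $H$ increases, and
$\alpha_x\beta_ye(H,L)=e(xHx^{-1},yLy^{-1})$.

\begin{lem}\label{lem:tight}
Let $\A$ act on $L^2(\A)$, and let $F$ range over the finite subsets of $G$.
\begin{enumerate}
\item[(a)] A vector $\xi$ lies in the range of $e(H,L)$ if and only if
\[ \sup_{h\in H}\|\alpha_h(1-E(LF))\xi\|\to0\quad\text{as }F\uparrow G. \]
\item[(b)] Given $L_1,\dots,L_m$, there is a sequence $h_n\in H$ such that, for all $i$ and $F$,
\[ \alpha_{h_n}(E(L_iF))\,(1-e(H,L_i))\to0\quad\text{strongly}. \]
\item[(c)] $e(H,L)e(H,L')=e(H,L\cap L')$.
\end{enumerate}
\end{lem}

\begin{proof}
On bounded subsets of $\A^{1,L}$, convergence in the $2$-norm of $\Tr_L$ implies strong convergence. If $p$ is
$(H,L)$-finite, then the $2$-norm of $\alpha_h(1-E(LF))p$ is independent of $h$ and tends to $0$. This proves
the ``only if'' part of (a).

For (b), put $r_i=1-e(H,L_i)$, and consider the vector $b=(r_iE(L_iF)r_i)_i$ in
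$\bigoplus_iL^2(\A^{1,L_i},\Tr_{L_i})$. The element of least norm in the closed convex hull of $\alpha(H)b$ is
$H$-invariant. Its $i$-th coordinate is positive and supported under $r_i$, and its spectral projections away
from $0$ are $(H,L_i)$-finite. So this element is zero. Pairing with $(E(L_iF))_i$ gives
\[ \inf_{h\in H}\sum_i\|\alpha_h(E(L_iF))\,r_i\,E(L_iF)\|_2^2=0. \]
Take $F_n\uparrow G$, and choose $h_n$ so that the sum for $F_n$ is less than $1/n$. This proves (b). If $\xi$
satisfies the condition in (a), then so does $(1-e(H,L))\xi$, and (b) forces this vector to vanish. This
completes (a).

The set $LF\cap L'F$ is a finite union of cosets of $L\cap L'$. So (a) gives
$e(H,L\cap L')=e(H,L)\wedge e(H,L')$. Let $\xi$ be in the range of $e(H,L)-e(H,L\cap L')$, and $\eta$ in the
range of $e(H,L')$. By (a), $\langle\alpha_h(E(LF\cap L'F))\xi,\eta\rangle$ tends to $\langle\xi,\eta\rangle$
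uniformly in $h$. By (b) for $L\cap L'$, it follows that $\langle\xi,\eta\rangle=0$. This proves (c).
\end{proof}

The next lemma compares the coupling with its mirror. In $e^\circ(L,K)$, the group $L$ acts through $\beta$
and $K$ acts through $\alpha$.

\begin{lem}\label{lem:return}
Let $H,L,K\leq\Gamma$, with $K$ parabolic. If $e(H,L)e^\circ(L,K)\neq0$, then $H\leq K$.
\end{lem}

\begin{proof}
Choose an $(H,L)$-finite projection $p$, and a projection $p'\in\A^{K,L}$ with $\Tr^\circ_K(p')<\infty$, such
that $pp'\neq0$. The number $\Tr_L(p\,\alpha_h(p')\,p)$ is positive and independent of $h\in H$. On the other
hand, for every fundamental projection $d$ of $\alpha$,
\[ \sum_{x\in G/K}\|\alpha_x(p')d\|_2^2=\Tr^\circ_K(p')<\infty. \]
So $\alpha_x(p')\to0$ strongly as $x\to\infty$ in $G/K$. Hence $H\cap K$ has finite index in $H$, and
$H\leq K$.
\end{proof}

We shall use the following consequence of \eqref{eq:sum}. Suppose that a random element $(p_s)$ of a countable
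$\Gamma$-set is fixed by $\alpha(H)$, and that $\beta_y(p_s)=p_{ys}$ for $y\in\Gamma$. Let $\Gamma_s$ be the
stabilizer of $s$. Then
\begin{equation}\label{eq:stab}
p_s\text{ is $(H,\Gamma_s)$-finite, and so }p_s\leq e(H,\Gamma_s).
\end{equation}

\begin{prop}\label{prop:support}
For each $H\leq\Gamma$ there is a unique random parabolic subgroup $\Phi_H$ such that
$e(H,L)=\sum_{L'\leq L}\Phi_H(L')$ for every parabolic $L$. Moreover:
\begin{enumerate}
\item[(a)] If $H\leq K\leq\Gamma$, then $\Phi_H$ and $\Phi_K$ commute, and a.s.\ $\Phi_H\leq\Phi_K$.
\item[(b)] If $H$ normalizes $K\leq\Gamma$, then $\Phi_H$ and $\Phi_K$ commute, and a.s.\ $\Phi_H$ fixes
$\sigma(\Phi_K)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:tight}(c), the projections $e(H,\Gamma_c)$ commute as $c$ ranges over all curves. Regard
them as the events $c\in A$ for a measurably varying set $A$ of curves. By the same lemma, a.s.\ $A$ contains
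every curve fixed by $\Gamma_{A_0}$, for every finite $A_0\subset A$. So $A$ is the set of curves fixed by
$\Gamma_A$, and $\Phi_H=\Gamma_A$ is the unique solution.

Suppose that $p\in\A^{H,Q}$ is a projection under $e(H,Q)$. Since $e(H,Q\cap L)$ is central in
$\A^{H,Q\cap L}$,
\[ p\,e(H,L)=p\,e(H,Q\cap L)=e(H,Q\cap L)\,p=e(H,L)\,p. \]
So $p$ commutes with $\Phi_H$. For (a), take $p=e(K,Q)$ with $Q$ parabolic. For (b), take $p=\Phi_K(L')$ and
$Q=\Gamma_{\sigma(L')}$, and use \eqref{eq:stab}.
\end{proof}

A \emph{magic matrix} on a countable set is a square matrix of projections each of whose rows and columns is a
random element.

\begin{prop}\label{prop:magic}
Let $\F$ be a family of parabolic subgroups, none of which contains another. Suppose that
$\bigvee_{L\in\F}e(H,L)=1$ for each $H\in\F$, and that the same holds for the mirror. Then
$e(H,L)=e^\circ(L,H)=\Phi_H(L)$ for $H,L\in\F$, and these projections form a magic matrix on $\F$.
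\end{prop}

\begin{proof}
The projections $e^\circ(L,K)$, $K\in\F$, commute and have supremum $1$. By Lemma \ref{lem:return}, those with
$K\neq H$ are orthogonal to $e(H,L)$. So $e(H,L)\leq e^\circ(L,H)$, and equality follows by symmetry. If
$L'\leq L$ and $\Phi_H(L')\neq0$, then $e^\circ(L,H)e(H,L')\neq0$, so $L\leq L'$. Thus $e(H,L)=\Phi_H(L)$, and
the rows are random elements. By symmetry, so are the columns.
\end{proof}

\section{Commuting subgroups}

In this section, we show that commuting subgroups cannot share all of their supporting pieces. This is the only
place where admissibility is used. The result is modelled on Ozawa's solidity theorem \cite{O1} and on Kida's
work in the commutative case \cite{K1}. The comparison of limits in Step 2 goes back to Kaimanovich and Masur
\cite{KM}.

\begin{prop}\label{prop:private}
Let $H$ and $K$ be commuting subgroups of $\Gamma$, with $H$ nonamenable. Then a.s.\ $\Phi_H$ has a supporting
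piece on which $\Phi_K$ acts trivially.
\end{prop}

\begin{proof}
The statement makes sense by Proposition \ref{prop:support}(b). Suppose that $q=\Phi_H(L)\Phi_K(L')\neq0$, and
that $L'$ acts nontrivially on each of the supporting pieces $W_1,\dots,W_m$ of $L$, where $m\geq0$.

Let $Q=\Gamma_{\sigma(L)}$, and for $1\leq i\leq m$ let $Q_i$ be the kernel of $Q\to\Mod(W_i)$. Then
$q\leq e(K,Q)$ and $q\,e(K,Q_i)=0$. Let $Q_0$ be the subgroup of $\Gamma$ normalizing both $L$ and $L'$. Then
$L\leq Q_0\leq Q$, and $q$ is $(H,Q_0)$-finite by \eqref{eq:stab}.

Choose $k_n\in K$ as in Lemma \ref{lem:tight}(b) for $Q_1,\dots,Q_m$. Let $\Xi:\A\to\A$ be the pointwise
weak$^*$ limit of the $\alpha_{k_n}$ along a free ultrafilter. It commutes with $\alpha(H)$ and $\beta(G)$. Let
$\widehat G$ be the Stone--\v Cech compactification of $G$, so that $\ell^\infty(G)=C(\widehat G)$. Passing to
biduals, we extend $E$ to a map from bounded Borel functions on $\widehat G$ to $\A^{**}$, and $\Xi$ to a normal
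map $\A^{**}\to\A$. Then
\[ \Theta(f)=q\,\Xi(E(f))\,q \]
is a countably additive, positive, $\A$-valued measure on $\widehat G$. It has total mass $q$ and is equivariant
under $Q_0$.

\emph{Step 1. If a bounded Borel function $f$ is invariant under right translation by $G$, then
$\Theta(f)\in\A^{H,1}$.} Fix $h\in H$ and let $E'=\alpha_h\circ E$. For $t\in G$, put
\[ w_t=\sum_{x\in G}E'(\{xt\})E(\{x\})\in\A^{1,G}. \]
We have $E'(f_0)w_t=w_tE(f_0(\,\cdot\,t))$ for continuous $f_0$, and hence, in $\A^{**}$, for bounded Borel
$f_0$. Put $R_F=1-\sum_{t\in F}w_t$. Since $f$ is right invariant,
\[ E(f)-E'(f)=R_FE(f)-E'(f)R_F. \]
Also $R_Fe_0=(1-E'(F))e_0$, so $\tau(R_FR_F^*)=\tau(R_F^*R_F)\to0$ as $F\uparrow G$.

Let $\omega=\Tr(b^*\,\cdot\,b)$, where $b\in E(F_0)\A$ and $F_0$ is finite. On $\A^{1,G}$, the functional $\omega$
is dominated by a multiple of $\tau$. So is $\omega\circ\Xi$, since $\tau$ is $\alpha$-invariant. The
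Cauchy--Schwarz inequality now gives $\omega(\Xi(E(f)-E'(f)))=0$. These functionals $\omega$ separate the points
of $\A$, and $\Xi(E'(f))=\alpha_h\Xi(E(f))$. This proves the claim.

\emph{Step 2. Limits in the Thurston boundary.} By Lemma \ref{lem:tight}(a) and (b), $\Theta$ is concentrated on
\[ \Omega=\bigcup_{x\in G}\overline{Qx}\ \setminus\bigcup_{x\in G,\ 1\leq i\leq m}\overline{Q_ix}. \]
This Borel set is invariant under $Q$ on the left and $G$ on the right. Choose a left $Q$-equivariant map
$r:G\to Q$, and a point $o_i$ in the Teichm\"uller space of $W_i$. The map $x\mapsto r(x)o_i$ extends to a
continuous $Q$-equivariant map $\ell_i$ from $\widehat G$ to the Thurston compactification. Since $\Mod(W_i)$ acts
properly on Teichm\"uller space, $\ell_i(z)$ is a projective measured lamination for each $z\in\Omega$.

Let $z\in\Omega$ and $t\in G$. There are two fixed points $o,o'$ of Teichm\"uller space such that $\ell_i(z)$ and
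$\ell_i(zt)$ are the limits of $yo$ and $yo'$ along the same ultrafilter of elements $y\in Q$. The ratio of the
length functions of $yo$ and $yo'$ is bounded above and below independently of $y$. So $i(\ell_i(z),\cdot)$ and
$i(\ell_i(zt),\cdot)$ vanish on the same measured laminations. In particular, the set $Z_i(z)$ of curves in $W_i$
having zero intersection with $\ell_i(z)$ is a right invariant function of $z$. Where it is empty, $\ell_i(z)$ is
minimal and filling, and its support is also right invariant.

\emph{Step 3. The limits fill.} If $Z_i(z)$ is nonempty, then it fills a proper subsurface of $W_i$, whose boundary
gives a nonempty multicurve in $W_i$. For a curve $c$ in $W_i$, let $a_c$ be the $\Theta$-measure of the set of
$z\in\Omega$ for which this multicurve contains $c$. By Step 1, $a_c\in\A^{H,Q_0\cap\Gamma_c}$. Since
$\sum_ca_c\leq(3g-3)q$, formula \eqref{eq:sum} gives $\Tr_{Q_0\cap\Gamma_c}(a_c)<\infty$. Hence $a_c$ is supported
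under $e(H,\Gamma_c)$. But $L$ moves $c$, so this projection is orthogonal to $q$. Therefore $a_c=0$.

\emph{Step 4. Amenability.} Let $\mathcal E$ be the product of the spaces of minimal filling laminations of the
$W_i$. By Steps 1--3, $\Theta$ pushes forward to an $L$-equivariant measure on $\mathcal E$ with values in
$\A^{H,1}$. Let $\nu$ be a finite scalar measure with the same null sets.

The action of $\Mod(W_i)$ on the $i$-th factor, which is the boundary of the curve complex of $W_i$, is amenable
for every quasi-invariant measure \cite[Chapter 3]{K1}. Apply this to measures dominating the marginals of $\nu$.
We get Borel maps $\mu_n:\mathcal E\to\Prob(\prod_i\Mod(W_i))$ with $\|\mu_n(lz)-l\mu_n(z)\|_1\to0$ for all
$l\in L$ and $\nu$-almost every $z$. The kernel of $L\to\prod_i\Mod(W_i)$ consists of multitwists, so it is
abelian. Averaging over this kernel and taking a weak$^*$ limit of the $\mu_n$, we obtain a unital positive
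$L$-equivariant map $\ell^\infty(L)\to L^\infty(\mathcal E,\nu)$. Thus there is a positive $L$-equivariant map
$\Psi:\ell^\infty(L)\to\A^{H,1}$ with $\Psi(1)=q$.

Since $q\in\A^{H,L}$ lies under $e(H,L)$, it dominates a nonzero $(H,L)$-finite projection $p$. By \eqref{eq:sum},
$\sum_{y\in G/L}\beta_y(p)$ is a $\tau$-integrable operator affiliated with $\A^{H,G}$. Choose a spectral
projection $p_0$ on which it is bounded and nonzero. Then
\[ f\longmapsto\sum_{y\in G/L}p_0\,\beta_y\bigl(p\,\Psi((y^{-1}f)|_L)\,p\bigr)\,p_0 \]
is a nonzero positive $G$-equivariant map $\ell^\infty(G)\to\A^{H,1}$. This contradicts admissibility.
\end{proof}

\section{Induced automorphisms of the set of sides}

In this section, we obtain a magic matrix on a set of large subsurfaces, and we show that it recognizes those with
connected boundary.

A minimal separating multicurve has two pieces, $X$ and $X^c$, which we call \emph{sides}. We denote the multicurve
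by $\partial X$. The group $\Gamma(X)$ is the kernel of $\Gamma_{\partial X}\to\Mod(X^c)$, so it is parabolic. A side
has \emph{type} $(h,n)$ if it has genus $h$ and $n$ boundary curves. Two sides of the same type differ by an element
of $\M$, which may be chosen to induce any given bijection between their boundary curves.

For sides $X\subset X'$, let $[X,X']$ be the set of sides between them, including both. Since $X'$ and $X^c$ are
connected, every component of the region between $X$ and $X'$ meets both boundaries. Hence one can pass from $X$ to
$X'$, through sides, in $\chi(X)-\chi(X')$ \emph{steps}, each of which attaches a pair of pants. A \emph{split}
attaches it along one curve and changes $(h,n)$ to $(h,n+1)$. A \emph{merge} attaches it along two curves and changes
$(h,n)$ to $(h+1,n-1)$. The interval $[X,X']$ has two elements exactly when there is one step.

Call a side $X$ \emph{good} if $X$ and $X^c$ are both active. This depends only on the type of $X$. A side lying
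between two good sides is good.

\begin{prop}\label{prop:sides}
There is a magic matrix $v(X,Y)$ on the set of good sides with the following properties, where $v_X$ denotes the row
of $X$.
\begin{enumerate}
\item[(a)] $v^\circ(Y,X)=v(X,Y)=v(X^c,Y^c)\leq e(\Gamma(X),\Gamma(Y))$, and $\alpha_x\beta_yv(X,Y)=v(xX,yY)$ for
$x,y\in\Gamma$.
\item[(b)] If $X\subset X'$, then $v_X$ and $v_{X'}$ commute, and a.s.\ $v_X\subset v_{X'}$.
\item[(c)] Suppose that $X\subset X'$ and $q=v(X,Y)v(X',Y')\neq0$. Then the projections $q\,v(X'',Y'')$, for
$X''\in[X,X']$ and $Y''\in[Y,Y']$, have all row and column sums equal to $q$. In particular, the two intervals have the
same cardinality.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be good. The groups $\Gamma(X)$ and $\Gamma(X^c)$ are commuting nonamenable normal subgroups of
$\Gamma_{\partial X}$. So $\Phi_{\Gamma(X)}$, $\Phi_{\Gamma(X^c)}$ and $\Phi_{\Gamma_{\partial X}}$ commute. Let
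$(L,L',L'')$ be a joint value which occurs with nonzero projection. Each of these three groups fixes $\sigma(L)$ and
$\sigma(L')$. In particular, $\sigma=\sigma(L)\cup\sigma(L')$ is a multicurve.

By Proposition \ref{prop:private}, $L$ has a supporting piece $W$ on which $L'$ is trivial, and $L'$ has a supporting
piece $W'$ on which $L$ is trivial. These are distinct active pieces of $\sigma$. A minimal subset of $\sigma$
separating them is the boundary of a good side, and it is fixed by $L''$.

For a good side $Y$, the group $\Gamma_{\partial Y}$ fixes only the curves of $\partial Y$. Hence Proposition
\ref{prop:magic} applies to the family of these groups, and $L''=\Gamma_{\partial Y}$ for some good $Y$. Then
$\sigma\subset\partial Y$, so we may label the sides so that $W=Y$ and $W'=Y^c$. Thus $L\leq\Gamma(Y)$ and
$L'\leq\Gamma(Y^c)$, and $Y$ is the only supporting piece of $L$.

Define $v_X$ to be the supporting piece of $\Phi_{\Gamma(X)}$. We have shown that
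\[ v(X,Y)+v(X,Y^c)=e(\Gamma_{\partial X},\Gamma_{\partial Y})=v^\circ(Y,X)+v^\circ(Y,X^c). \]
Lemma \ref{lem:return} gives $v(X,Y)v^\circ(Y,X^c)=0$, since $\Gamma(X)\not\leq\Gamma(X^c)$. So
$v(X,Y)\leq v^\circ(Y,X)$, and equality follows by symmetry. This proves (a), and shows that $v$ is magic.

Part (b) follows from Proposition \ref{prop:support}(a). The row sums in (c) follow from (b), and the column sums from
its mirror. Summing all the entries in two ways gives the last assertion.
\end{proof}

We call a good side \emph{loose} if it belongs to a finite interval of good sides with more than two elements. By
Proposition \ref{prop:sides} and its mirror, if $v(X,Y)\neq0$, then $X$ is loose if and only if $Y$ is loose.

Consider an interval with two steps. If the region between its ends has two components which are pairs of pants, then
the interval has four elements. Otherwise the region has a component of Euler characteristic $-2$, and mapping classes
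supported there show that the interval is infinite. We draw three conclusions.
\begin{enumerate}
\item[(L1)] A side with one boundary curve is not loose. Indeed, every interval with two steps containing it is of the
second kind.
\item[(L2)] Let $Y_-\subset Y\subset Y_+$ be good sides, each one step from the next. Suppose that the two pairs of
pants are adjacent to $m_-$ and $m_+$ curves of $\partial Y$, and that $m_-+m_+\leq|\partial Y|$. Then $Y$ is loose.
Indeed, we can move $Y_+$ by a mapping class preserving $Y$ so that these two sets of curves are disjoint.
\item[(L3)] If the types $(h,2)$ and $(h+2,2)$ are good, then the types $(h,2)$, $(h,3)$, $(h+1,2)$ and $(h+2,2)$ are
loose. Indeed, start with a side of type $(h,2)$, and attach a two-holed torus to each boundary curve by a split
followed by a merge. Carrying out these operations independently gives a $3\times3$ grid of good sides. It contains
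the listed types, and each of its unit squares is a finite interval.
\end{enumerate}

\begin{prop}\label{prop:types}
Suppose that $v(X,Y)\neq0$. If $X$ has type $(k+1,1)$, then $|\partial Y|=1$. If $X$ has type $(k,3)$, then
$|\partial Y|>1$.
\end{prop}

\begin{proof}
Suppose first that $g\geq2k+3$. The types $(k,2)$ and $(k+2,2)$ are good, so the second assertion follows from (L1) and
(L3). For the first, choose a chain $X_0\subset\dots\subset X_4$, with $X_1=X$, of types
\[ (k,2),\quad(k+1,1),\quad(k+1,2),\quad(k+2,1),\quad(k+2,2). \]
The $v_{X_i}$ commute. Let $Y_0\subset\dots\subset Y_4$ be a joint value with nonzero projection and with $Y_1=Y$. Put
$n_i=|\partial Y_i|$. Consecutive $Y_i$ differ by one step, so $n_{i+1}=n_i\pm1$. By (L1) and (L3), $n_0,n_2,n_4\geq2$,
and $Y_1$ and $Y_3$ are not loose.

The pair of pants between $Y_1$ and a neighbor in the chain is adjacent to one curve of $\partial Y_1$ if the neighbor
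has more boundary curves, and to two curves if it has fewer. So (L2) excludes $n_1\geq4$. It excludes $n_1=2$, since
then $n_0=n_2=3$. It also excludes $n_1=3$ unless $n_0=n_2=2$. Hence $n_1\in\{1,3\}$ and $n_0=n_2=2$. The same argument
for $Y_3$ gives $n_4=2$. Therefore $Y_0$ and $Y_4$ have types $(h,2)$ and $(h+2,2)$ for some $h$. Now (L3) excludes
$n_1=3$.

Suppose next that $g=4$, $k=1$, and $N$ is $\T$ or the Johnson kernel. One-holed tori are not active, so good sides have
Euler characteristic $-2$, $-3$ or $-4$. In both assertions, $X$ is the middle term of a chain of three good sides. So
$\chi(Y)=-3$, and $|\partial Y|$ is odd.

Put $H=\Gamma(X)\cap\Gamma(X^c)$ and $L=\Gamma(Y)\cap\Gamma(Y^c)$. These are the groups of multitwists in $\Gamma$ about
$\partial X$ and $\partial Y$. Such a group is nontrivial when there is one curve. It is trivial when there are at least
three, since a nontrivial multitwist then acts nontrivially on homology. Now $v(X,Y)\leq e(H,L)$ and $e^\circ(1,1)=1$.
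So, by Lemma \ref{lem:return}, $L=1$ implies $H=1$. The converse holds by symmetry, and both assertions follow.
\end{proof}

\section{Nonseparating curves}

In this section, we obtain a magic matrix on the set $\mathcal V$ of nonseparating curves.

Fix $a\in\mathcal V$ and a coorientation of $a$. The group $\Gamma_a$ preserves the coorientation. A \emph{flag at $a$}
is a chain of sides $X_0\subset X_1\subset X_2$ of types $(k,2)$, $(k,3)$ and $(k+1,2)$, each of which has $a$ as a
boundary curve and lies on its positive side. These sides are good, since $g\geq2k+2$.

\begin{prop}\label{prop:flag}
Let $(X_0,X_1,X_2)$ be a flag at $a$. Then a.s.\ there is a nonseparating curve $d$ such that
$\partial v_{X_i}\cap\partial v_{X_j}=\{d\}$ for all $i\neq j$.
\end{prop}

\begin{proof}
Let $(Y_0,Y_1,Y_2)$ be a joint value with nonzero projection. Each of $X_0$ and $X_2$ is one step from a side of type
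$(k+1,1)$. By Proposition \ref{prop:types}, $\partial Y_0$ and $\partial Y_2$ are therefore bounding pairs. The region
between $Y_0$ and $Y_2$ has Euler characteristic $-2$. So it is either a four-holed sphere, or the disjoint union of an
annulus and a two-holed torus.

In the first case, $[Y_0,Y_2]$ contains a side with one boundary curve. But every side strictly between $X_0$ and $X_2$
has $a$ in its boundary, and so has type $(k,3)$. This contradicts Propositions \ref{prop:sides}(c) and
\ref{prop:types}. Hence the second case holds. Let $d$ be the core of the annulus. The other two curves of
$\partial Y_1$ lie in the interior of the two-holed torus, and the result follows.
\end{proof}

Thus each flag determines a random element of $\mathcal V$, and two flags with two members in common determine the same
one. We remove the dependence on the flag by Putman's method \cite{Pu}.

\begin{prop}\label{prop:independent}
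All flags at $a$ determine the same random element of $\mathcal V$.
\end{prop}

\begin{proof}
Let $\Sigma$ be $S$ cut along $a$. Its mapping class group, relative to the boundary, acts transitively on the flags at
$a$. Fix a flag, and let $Z$ be the two-holed torus between $X_0$ and $X_2$. Let $J$ be the subgroup generated by the
mapping classes supported in $Z$, in $X_1$, or in $X_1^c$. Each of these generators fixes two members of the flag. So it
suffices to show that $J$ is the whole group.

The group $J$ contains the boundary twists. Collapse the boundary curves of $\Sigma$ to marked points $x\in X_0$ and
$y\in X_2^c$. Lickorish's generating curves for the unmarked surface can be chosen so that one lies in $Z$ and the others
lie in $X_1$ or $X_1^c$. By the Birman exact sequence \cite[Chapter 4]{FM}, it remains to show that $J$ contains all point
pushes of $x$ and of $y$. By symmetry, we consider only $x$.

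The loops at $x$ whose pushes lie in $J$ form a $J$-invariant subgroup $\Pi$ of the fundamental group, and $\Pi$ contains
all loops in $X_1$. Take a simple loop in $Z\cap X_1$ which does not separate $Z$, joined to $x$ through $X_0$. Its images
under mapping classes of $Z$ generate $\pi_1(Z)$. So $\Pi$ contains all loops in $X_2$. In particular, $\Pi$ contains a
loop which meets $X_1^c$ in a single simple arc joining the two curves of $\partial X_1\setminus\{a\}$. Mapping classes of
$X_1^c$ carry this arc to every simple arc with the same endpoints. The resulting loops, together with the loops in $X_1$,
generate the fundamental group.
\end{proof}

\begin{prop}\label{prop:curves}
The projections $p(a,d)=e(\Gamma_a,\Gamma_d)$ form a magic matrix on $\mathcal V$, and
$p(a,d)=p^\circ(d,a)=\Phi_{\Gamma_a}(\Gamma_d)$. For $H\leq\Gamma$ and $d\in\mathcal V$,
\begin{equation}\label{eq:fix}
e(H,\Gamma_d)=\sum_{a\in\mathcal V,\ H\leq\Gamma_a}p(a,d).
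\end{equation}
\end{prop}

\begin{proof}
The random curve of Proposition \ref{prop:independent} is fixed by $\alpha(\Gamma_a)$ and is equivariant under
$\beta(\Gamma)$. By \eqref{eq:stab}, $\bigvee_{d\in\mathcal V}e(\Gamma_a,\Gamma_d)=1$. The complement of $a$ is active, so
$\Gamma_a$ fixes no other curve. Hence Proposition \ref{prop:magic} applies to the groups $\Gamma_a$.

If $H\leq\Gamma_a$, then $p(a,d)\leq e(H,\Gamma_d)$. Otherwise these projections are orthogonal, by Lemma
\ref{lem:return}. Since the column of $d$ has sum $1$, this proves \eqref{eq:fix}.
\end{proof}

\section{One-holed tori}

Write $p_a$ for the row of $a$. In this section, we show that $p_a$ and $p_b$ commute when $a$ and $b$ form a
nonseparating pair or meet once.

For $H\leq\Gamma$, let $A_H$ be the random set of nonseparating curves fixed by $\Phi_H$. The event $d\in A_H$ is given by
\eqref{eq:fix}. If $H$ fixes $a$, then $A_H$ commutes with $p_a$ and a.s.\ contains it, by Proposition
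\ref{prop:support}(a). Summing \eqref{eq:fix} over $d$ shows that the cardinality of $A_H$ is a.s.\ the number of
nonseparating curves fixed by $H$.

Call two distinct disjoint nonseparating curves an \emph{active pair} if all their pieces are active. Every nonseparating
pair is active.

\begin{prop}\label{prop:disjoint}
If $\{a,b\}$ is an active pair, then $p_a$ and $p_b$ commute, and they are a.s.\ distinct and disjoint.
\end{prop}

\begin{proof}
The group $H=\Gamma_a\cap\Gamma_b$ fixes only $a$ and $b$. So a.s.\ $A_H$ has two elements. They are disjoint, since a
subgroup of $\Gamma$ fixing two intersecting curves $c,d$ fixes all the curves $D_c^n(d)$. Let $q$ be the projection on
which $A_H=\{c,d\}$. Then
\[ q\,(p(a,c)+p(a,d))=q=q\,(p(a,c)+p(b,c)). \]
So $q\,p(b,c)=q\,p(a,d)$, and likewise $q\,p(b,d)=q\,p(a,c)$. The result follows.
\end{proof}

\begin{prop}\label{prop:torus}
For each one-holed torus $T$ there is a random one-holed torus $t_T$ such that, for every curve $a$ in $T$, $t_T$ commutes
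with $p_a$ and a.s.\ contains it.
\end{prop}

\begin{proof}
Let $H=\Gamma(T^c)$. The nonseparating curves fixed by $H$ are those in $T$, so $A_H$ is a.s.\ infinite. No two distinct
curves in $T$ are disjoint. By \eqref{eq:fix} and the mirror of Proposition \ref{prop:disjoint}, we get
$e(H,\Gamma_c)e(H,\Gamma_d)=0$ for every active pair $\{c,d\}$. So a.s.\ $A_H$ contains no active pair.

It follows that $A_H$ contains no two distinct disjoint curves at all. Indeed, such curves would form a bounding pair with
an inactive side. Then $\Phi_H$ would fix all curves in that side, which has positive genus, and $A_H$ would contain a
nonseparating pair.

Consequently $A_H$ lies in a single piece $W$ of $\sigma(\Phi_H)$ on which $\Phi_H$ is trivial, and every boundary curve of
$W$ separates $S$. So $W$ has positive genus and does not contain two distinct disjoint nonseparating curves. Thus $W$ is a
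one-holed torus, and we set $t_T=W$.
\end{proof}

Two distinct curves $a,b$ in a one-holed torus fill it. So they determine this torus, which we denote by $T(a,b)$, and a
curve disjoint from both is disjoint from every curve in it. The first half of the next proof adapts the method used by
Schmidt \cite{Sc} for the Petersen graph. The second half is a form of Ivanov's characterization of curves which meet once
\cite{Iv2}.

\begin{prop}\label{prop:once}
If $i(a,b)=1$, then $p_a$ and $p_b$ commute, and a.s.\ $i(p_a,p_b)=1$.
\end{prop}

\begin{proof}
Choose $c$ so that $i(b,c)=1$ and $\{a,c\}$ is a nonseparating pair. Then $p_a$ and $p_c$ commute. Fix curves $a'\neq a''$
and curves $c',c''$, and put
\[ Z(b')=p(c,c')\,p(a,a')\,p(b,b')\,p(a,a'')\,p(c,c''). \]
Then $\sum_{b'}Z(b')=0$. We claim that at most one term is nonzero.

Suppose that $Z(b')\neq0$. Since $t_{T(a,b)}$ commutes with $p_a$ and $p_b$, the curves $a',b',a''$ lie in a common one-holed
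torus. Interchanging the commuting outer factors shows that $p(c,c')p(b,b')p(c,c'')\neq0$. So $c',b',c''$ also lie in a
common one-holed torus. Entries in a column are orthogonal, so $b'\neq c'$, and hence $b'$ meets $c'$. By Proposition
\ref{prop:disjoint}, $c'$ is disjoint and distinct from $a'$, and $c''$ is disjoint from $a''$.

If $c'=c''$, then this curve is disjoint from $a'$ and $a''$, and therefore from $b'$. This is a contradiction, so
$c'\neq c''$. Now $b'$ lies in both $T(a',a'')$ and $T(c',c'')$. These tori are different, since $a'$ and $c'$ are distinct
and disjoint. So they have at most one curve in common. This proves the claim.

It follows that every $Z(b')$ vanishes. Summing over $c'$ and $c''$ gives $p(a,a')p(b,b')p(a,a'')=0$ whenever $a'\neq a''$.
So $p_a$ and $p_b$ commute. The same holds for $p_b$ and $p_c$.

Let $(a',b',c')$ be a joint value of these three random curves with nonzero projection. The curve $c'$ misses $a'$ and meets
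$b'$. So it crosses $T'=T(a',b')$ in $m\geq1$ arcs parallel to $a'$, and $i(b',c')=m\,i(a',b')$. Exchanging the roles of $a'$
and $c'$ shows that $m=1$. Put $n=i(a',b')=i(b',c')$.

A regular neighborhood of $T'\cup c'$ is a two-holed torus whose boundary curves are essential in $S$. Cap it off with two
discs. Then $b'\cup c'$ cuts the resulting torus into $n$ rectangles, and the caps lie on opposite sides of an arc of
$c'\setminus b'$. If $n>1$, they lie in different rectangles, so a regular neighborhood of $b'\cup c'$ has two boundary
components which are essential in $S$. This is impossible, since $b'$ and $c'$ fill a one-holed torus. So $n=1$.
\end{proof}

\section{Induced homeomorphisms}

In this section, we show that all the projections $p(a,d)$ commute, and we deduce Theorem \ref{main}.

\begin{thm}\label{thm:coupling}
Every admissible coupling contains a random element $P$ of $\M^*$ such that
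\[ \alpha_x\beta_yP(f)=P(yfx^{-1})\qquad(x,y\in G,\ f\in\M^*). \]
\end{thm}

\begin{proof}
For $A\subset\mathcal V$, let $\D(A)$ be the von Neumann algebra generated by the $p_a$, $a\in A$. We identify a one-holed
torus with its set of curves. Suppose that $A$ is finite and $\D(A)$ is abelian, and let $z\in\mathcal V$. If, for the
projection $q$ of each joint value, there is at most one $z'$ with $p(z,z')q\neq0$, then $p_z$ belongs to $\D(A)$. We apply
this observation twice. Primes denote the values of the corresponding random curves.

\emph{(i) If $a,b,c$ lie in a one-holed torus $T$ and pairwise meet once, then $\D(T)=\D(\{a,b,c\})$.} The latter algebra is
abelian by Proposition \ref{prop:once}. Let $z\neq c$ be the other curve in $T$ which meets $a$ and $b$ once. By Propositions
\ref{prop:torus} and \ref{prop:once}, $z'$ must lie in $T(a',b')$, meet $a'$ and $b'$ once, and differ from $c'$. This
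determines $z'$. The claim follows by moving through adjacent triangles of the Farey graph.

\emph{(ii) If $\{a,c\}$ is a nonseparating pair and $b$ meets both curves once, then $\D(T(b,c))\subset\D(T(a,b)\cup\{c\})$.}
Put $w=D_b(a)$ and $z=D_b(c)$. The curves $b,c,w$ pairwise meet once, so $\D(\{b,c,w\})$ is abelian. The pair $\{w,z\}$ is
nonseparating. So $z'$ must lie in $T(b',c')$ and be disjoint from $w'$. Since $w'$ meets $b'$, there is at most one such
curve. Hence $p_z$ belongs to $\D(\{b,c,w\})$, and (i) gives the claim.

Let $C$ be a Humphries system of $2g+1$ curves \cite[Chapter 4]{FM}. Any two of its curves either meet once or form a
nonseparating pair, its intersection graph is a tree, and its twists generate $\M$. Let $\D_C$ be generated by the algebras
$\D(T(a,b))$, where $\{a,b\}$ ranges over the edges of this tree. By (ii), $\D_C$ is generated by $\D(C)$ and any one of these
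algebras. By (i), it therefore equals $\D(C\cup\{D_b(a)\})$ for any edge $\{a,b\}$. No curve of $C$ meets both $a$ and $b$. So
$D_b(a)$ meets each curve of $C$ at most once, and is homologous to none of them. By Propositions \ref{prop:disjoint} and
\ref{prop:once}, $\D_C$ is abelian.

Let $b\in C$ and $C'=D_b^{\pm1}(C)$. Every curve of $C'$ lies in the torus of an edge of $C$, and the two systems share the
torus of any edge at $b$. So $\D_{C'}\subset\D_C$. This holds for every Humphries system, so $\D_{f(C)}\subset\D_C$ for all
$f\in\M$. Hence all the $p_a$ commute.

They therefore define a measurably varying map $\mathcal V\to\mathcal V$. It is a.s.\ bijective, because $p$ is magic. By
Proposition \ref{prop:once} and its mirror, it is a.s.\ an automorphism of the graph on $\mathcal V$ whose edges join curves
which meet once. For $g\geq3$, the automorphism group of this graph is $\M^*$, by a theorem of Schmutz Schaller \cite{SS}. So
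$P(f)=\bigwedge_ap(a,f(a))$ is a random element of $\M^*$. Finally, $\alpha_x\beta_yp(a,d)=p(xa,yd)$ for $x,y\in G$, since
$\Gamma$ is normal in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Identify $\LL(G)$ with $\LL(\Lambda)$ by the given isomorphism. This algebra is a factor, so both groups have infinite
conjugacy classes. By \cite[Theorem 3.1]{IPV}, the isomorphism has the required form provided that
\[ \inf_{x\in G}\ \max_{s\in\Lambda}|\hat u_x(s)|>0. \]

Apply Theorem \ref{thm:coupling} to the coupling of Proposition \ref{prop:wstar}. The sum of the $P(f)$ over representatives of
$G\backslash\M^*$ is a fundamental projection for $\beta$, so it has trace $\Tr(e_0)=1$. Choose $f$ with
$\varepsilon=\Tr(P(f))>0$. The function $\Tr(P(\cdot))$ is constant on $GfG$. So this double coset is a finite disjoint union
$Gf_1\cup\dots\cup Gf_m$. Put $q=P(f)$ and $q'=\sum_jP(f_j)$. For each $x\in G$ there is then $y\in G$ with
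$\Tr(\alpha_x\beta_y(q)\,q')=\varepsilon$.

As $F\uparrow G$, the compressions of $q$ and $q'$ by $E(F)$ converge to $q$ and $q'$ in the $2$-norm, and they are dominated by
$E(F)$. So there is a finite set $F$, independent of $x$, such that
\[ \varepsilon/2\leq\Tr\bigl(\alpha_x\beta_y(E(F))\,E(F)\bigr)\leq|F|^2\max_s|\hat u_x(s)|^2. \]
The second inequality follows from \eqref{eq:height}. This proves (1).

(2) Let $\psi$ be an automorphism of $G$. Let $G\times G$ act on $G$ by $(x,y)s=ys\psi(x)^{-1}$. This makes $\ell^\infty(G)$ a
coupling, which is admissible by Proposition \ref{prop:abelian}. Theorem \ref{thm:coupling} gives an equivariant map $G\to\M^*$.
Its value $f$ at the identity satisfies $\psi(x)=fxf^{-1}$.

By (1), every automorphism of $\LL(G)$ is therefore of the form $u_x\mapsto\chi(x)u_{fxf^{-1}}$, with $f\in G^*$, up to an inner
automorphism. Suppose that this map is itself conjugation by a unitary $w$. The absolute values of the Fourier coefficients of $w$
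are then invariant under $s\mapsto fxf^{-1}sx^{-1}$. By \eqref{eq:icc}, $f\in G$ and $w$ is a scalar multiple of $u_f$. So $\chi$
is trivial, and (2) follows.

(3) By Proposition \ref{prop:iv}, an amenable normal subgroup of $G$ meets $\Gamma$ trivially. It is therefore finite, and so
trivial by \eqref{eq:icc}. A group with no nontrivial amenable normal subgroup has a unique trace on its reduced $C^*$-algebra
\cite{BKKO}. Hence an isomorphism $C^*_r(G)\to C^*_r(\Lambda)$ preserves the canonical traces and extends to the von Neumann
algebras. Now apply (1).

(4) By Proposition \ref{prop:abelian} and Theorem \ref{thm:coupling}, every measure equivalence coupling of $G$ with itself has an
equivariant map to $\M^*$. By \eqref{eq:icc}, the only probability measure on $\M^*$ invariant under conjugation by $G$ is the point
mass at the identity. Under these two conditions, Furman's argument, as stated in \cite[Theorem 3.5]{K3}, applies to any measure
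equivalence coupling $\Omega$ of $G$ and $\Lambda$. It gives a homomorphism $\varphi:\Lambda\to\M^*$ and a
$(G\times\Lambda)$-equivariant map $\Omega\to\M^*$.

Choose $f$ whose fiber has positive measure. This measure is finite and $\ker\varphi$ preserves the fiber, so $\ker\varphi$ is
finite. Both groups have fundamental domains of finite measure. As in (1), $Gf\varphi(\Lambda)$ is therefore a finite union of cosets
of $G$, and also of $\varphi(\Lambda)$. So $f\varphi(\Lambda)f^{-1}$ is commensurable with $G$.
\end{proof}

\end{document}
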